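\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\Var}{Var}

\title{Equidistribution without averaging for toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be an ergodic measure for an endomorphism $T_A$ of $\T^d$, with positive entropy on all algebraic factors. We show that if $T_B$ is an independent endomorphism, then the whole sequence $T_B^n\mu$ converges to Haar measure. The matrices need not be irreducible, hyperbolic or diagonalizable, and they need not commute. This proves, in a strong form, the toral case of a convergence statement conjectured by Bergelson, Einsiedler and Tseng. We deduce it from a description of the large Fourier coefficients of $\mu$: they occur only at sums of boundedly many vectors from finitely many rational $A$-orbits.
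\end{abstract}

\section{Introduction}

Let $A$ be a non-singular $d\times d$ integer matrix, let $T_A$ be the endomorphism it induces on $\T^d=\R^d/\Z^d$, and let $\mu$ be a $T_A$-invariant probability measure. We study the images of $\mu$ under the powers of a second endomorphism $T_B$. When the two maps are arithmetically unrelated, one expects that
\begin{equation}\label{Eq conv}
T_B^n\mu\longrightarrow\lambda \quad\text{weak-* as } n\to\infty,
\end{equation}
where $\lambda$ is Haar measure. On the circle, Furstenberg conjectured \eqref{Eq conv} for all non-atomic $\mu$ (see \cite{Lyons}). Badea and Grivaux \cite{BG} showed that this is too much to ask. For measures of positive entropy there is the following classical result.

\begin{theoremA}[Johnson and Rudolph \cite{JR}]
Let $p,q\ge2$ be multiplicatively independent integers, and let $\mu$ be a $T_p$-invariant ergodic measure on $\T$ with positive entropy. Then $T_q^n\mu\to\lambda$ along a set of integers $n$ of density one.
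\end{theoremA}

Our concern is with tori of higher dimension. There, jointly invariant measures of positive entropy were classified by Katok and Spatzier \cite{KS} and by Einsiedler and Lindenstrauss \cite{EL}. Pointwise equidistribution theorems in the spirit of Host \cite{Host1} were obtained by Meiri and Peres \cite{MP}, Host \cite{Host2}, Algom \cite{Algom} and Hochman \cite{HochmanToral}, under various assumptions on the matrices. These equidistribution theorems concern averages over $n$, and so they give no control along a prescribed sparse sequence of times. Bergelson, Einsiedler and Tseng \cite[Section 2.3, footnote]{BET} considered commuting maps with no rank one factors, and a measure $\mu$ of nearly maximal entropy. They conjectured, by analogy with Theorem A, that the averages $\frac1N\sum_{n<N}T_B^n\mu$ converge to $\lambda$.

We prove that \eqref{Eq conv} itself holds, with no averaging and no exceptional times. An \emph{algebraic factor} of an endomorphism is its action on $\T^d/G$, where $G\neq\T^d$ is an invariant subtorus. We say that an ergodic measure $\mu$ has \emph{positive entropy on all algebraic factors} if, for every $k\ge1$, each $T_A^k$-ergodic component of $\mu$ projects to a measure of positive entropy on each algebraic factor of $T_A^k$.

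\begin{theorem}\label{Main Theorem}
Let $A,B$ be non-singular $d\times d$ integer matrices satisfying one of the following conditions.
\begin{enumerate}
\item $AB=BA$, and $B^p-A^q$ is invertible for all $p\ge1$ and $q\in\Z$.
\item $\beta^p\ne\alpha^q$ for all eigenvalues $\alpha$ of $A$ and $\beta$ of $B$, and all $p\ge1$ and $q\in\Z$.
\end{enumerate}
Let $\mu$ be a $T_A$-invariant ergodic measure with positive entropy on all algebraic factors. Then $T_B^n\mu\to\lambda$. More generally, for all $f_1,\dots,f_k\in C(\T^d)$,
\begin{equation}\label{Eq multiple}
\int\prod_{l=1}^k f_l\circ T_B^{n_l}\,d\mu-\int\prod_{l=1}^k f_l\circ T_B^{n_l}\,d\lambda\longrightarrow0\qquad\text{as }\min_l n_l\to\infty .
\end{equation}
\end{theorem}

Condition (1) holds for every commuting pair with no rank one factors, since a non-zero left kernel of $B^p-A^q$ defines such a factor. The entropy hypothesis is easy to check in the two cases of most interest.

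\begin{Corollary}\label{Cor}
Let $A,B$ satisfy (1) or (2), and let $\mu$ be $T_A$-invariant and ergodic. Then \eqref{Eq conv} and \eqref{Eq multiple} hold in each of the following cases.
\begin{itemize}
\item[(a)] All powers of $A$ have irreducible characteristic polynomials, and $h_\mu(T_A)>0$.
\item[(b)] No eigenvalue of $A$ is a root of unity, and $h_\mu(T_A)>h_{\rm top}(T_A)-\log|\alpha|$ for every eigenvalue $\alpha$ of $A$ with $|\alpha|>1$.
\end{itemize}
\end{Corollary}

Part (b) settles the conjecture from \cite{BET} on tori. It has to be read for ergodic measures, as a small atom at $0$ shows. We do not address its counterpart for quotients of semisimple groups. Our convergence also comes with no rate, so it does not yield pointwise theorems. However, \eqref{Eq multiple} with $k=2$ does show that along \emph{every} increasing sequence of times, the empirical measures of the $T_B$-orbit of $x$ tend to $\lambda$ in $\mu$-probability.

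Theorem \ref{Main Theorem} follows from a result about the single map $T_A$. We write frequencies as row vectors, and put $e(t)=e^{2\pi i t}$ and $\widehat\mu(\xi)=\int e(\xi x)\,d\mu(x)$. Call $A$ \emph{non-degenerate} if no eigenvalue of $A$, and no ratio of two distinct eigenvalues, is a root of unity.

\begin{theorem}\label{Structure Theorem}
Let $A$ be non-degenerate and let $\mu$ be $T_A$-invariant and ergodic. There is a rational $A$-invariant subspace $V\subseteq\R^d$ such that $\mu$ projects to a measure of zero entropy on $\R^d/(V+\Z^d)$, and the following holds. For every $\epsilon>0$ there are $r\in\mathbb N$ and a finite set $F\subset\Q^d$ such that every $\xi\in\Z^d$ with $|\widehat\mu(\xi)|\ge\epsilon$ agrees on $V$ with a sum
\[
c_1A^{m_1}+\dots+c_sA^{m_s},\qquad 0\le s\le r,\quad c_i\in F,\quad m_i\in\Z .
\]
\end{theorem}

Sums of this form cannot be avoided. If $\mu$ is mixing of all orders and $c_i\in\Z^d$, then $\widehat\mu(\sum c_iA^{m_i})\to\prod\widehat\mu(c_i)$ as the exponents $m_i\geq 0$ move apart.

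Here is an outline of the argument. Let $\psi(u)$ be the mean square Fourier transform, at a \emph{real} frequency $u$, of the conditional measures of $\mu$ on unstable leaves. The numbers $\psi(uA^n)$ decrease to a limit $\Phi(u)$, and $|\widehat\mu(\xi)|^2\le\Phi(\xi)$. We prove two facts about $\Phi$. The first, Claim \ref{Claim peel}, says that if $\Phi(u+v)\ge\epsilon$ and $v$ is a very small perturbation of $u$, then $\Phi(v)$ exceeds $\Phi(u+v)$ by a definite amount. We can then rescale $v$ by a power of $A$ and repeat, and the process must stop after boundedly many steps.

The second fact, Proposition \ref{Prop rational}, says that $\Phi(u)>0$ forces $u$ to be rational on the directions in which the conditional measures spread. To prove it we write the phase as $Y=y+z$, where $z$ is the contribution of one long block of digits. Both $y$ and $Y$ turn out to be almost independent of $z$. Since $Y$ is biased, $z$ can then have almost no entropy, and this produces very good rational approximations to $u$ at all scales. Finally, a theorem on sums of $S$-units shows that $\xi B^n$ is not of the form in Theorem \ref{Structure Theorem}.

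The principle that an independent summand raises entropy, unless the measure is already uniform, underlies the work of Lindenstrauss, Meiri and Peres \cite{LMP} and Hochman's inverse theorem \cite{HochmanInv}. We use a Fourier form of it, which we prove directly and which is insensitive to the geometry of $A$. The comparison of rational approximations at consecutive scales follows the argument of Shmerkin and Solomyak presented in \cite{HochmanInv}. The last step generalizes the theorem of Senge and Straus \cite{SS} on the digits of $q^n$ in base $p$.

\section{On the proof of Theorem \ref{Main Theorem}}

\subsection{Information and linear recurrences}

We write $H$ for Shannon entropy and $I$ for mutual information. Suppose $|f|,|g|\le1$, where $f$ is $\mathcal A\vee\mathcal C$-measurable and $g$ is $\B\vee\mathcal C$-measurable. The inequalities of Pinsker and Jensen give
\begin{equation}\label{Eq Pinsker}
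\E\big|\,\E[fg|\mathcal C]-\E[f|\mathcal C]\,\E[g|\mathcal C]\,\big|\le\sqrt{2I(\mathcal A;\B|\mathcal C)} .
\end{equation}
We need two results from number theory.

\begin{theorem}[Schmidt \cite{Schmidt}]\label{Thm Schmidt}
There is $D=D(d)$ with the following property. Let $(\ell_j)_{j\in\Z}$ be a non-zero complex sequence satisfying a linear recurrence of order $d$. Suppose the characteristic roots are non-zero, and no ratio of two distinct roots is a root of unity. Then $\ell_j=0$ for at most $D$ values of $j$.
\end{theorem}

\begin{theorem}[Evertse {\cite[Theorem 1]{Evertse}}]\label{Thm Evertse}
Let $\mathbb K$ be a number field, with absolute values normalized to satisfy the product formula. Let $S$ be a finite set of places containing the infinite ones, and put ${\rm Ht}(X)=\prod_v\max_i|X_i|_v$. For each $k$, only finitely many projective points $X=(X_0:\dots:X_k)$ have $S$-integral coordinates such that $\sum_iX_i=0$, no proper non-empty subsum vanishes, and
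\[
\prod_{i}\prod_{v\in S}|X_i|_v\le {\rm Ht}(X)^{1/2}.
\]
\end{theorem}

\subsection{Digits and the past}\label{Section digits}

Until Section \ref{Section final}, $A$ and $\mu$ are as in Theorem \ref{Structure Theorem}, and $h=h_\mu(T_A)$. Write $\R^d=E^+\oplus E^-$, where the invariant subspaces $E^+$ and $E^-$ correspond to the eigenvalues of modulus $>1$ and $\le1$. Decompose vectors as $x=x^++x^-$ accordingly. Fix $\theta\in(0,1)$ with $\|A^{-n}|_{E^+}\|=O(\theta^n)$, and note that $\|A^n|_{E^-}\|=O(n^d)$.

We realize the natural extension of $\mu$ as a stationary ergodic process $(x_n)_{n\in\Z}$ in $[0,1)^d$, with law $\PP$ and shift $\sigma$. The \emph{digits} $a_n=Ax_{n-1}-x_n$ lie in a finite set $\mathcal D\subset\Z^d$. We abbreviate $a_i^j=(a_i,\dots,a_j)$. For $n\ge0$,
\begin{equation}\label{Eq gamma}
\gamma_n:=\sum_{k=1}^nA^{n-k}a_k=A^nx_0-x_n,\qquad\text{and hence}\qquad x_0^+=\sum_{k\ge1}A^{-k}a_k^+ .
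\end{equation}
Let $\F_n$ be the $\sigma$-algebra generated by $a_{-\infty}^n$ and $x_n^-$. Then $\F_{n+1}$ is generated by $\F_n$ and $a_{n+1}$.

\begin{Lemma}\label{Lemma entropy}
We have $H(a_1^n|\F_0)=nh$ and $H(a_1^n)=nh+o(n)$.
\end{Lemma}

\begin{proof}
Let $h'\le h$ be the entropy of the digit process. Let $g(x)$ denote the cell containing $x$ in a cubical grid whose boundaries are null for the laws of $x_0$ and $x_0^-$. Let $\omega_n$ be a rounding of $x_0^-$ to precision $n^{-d-1}$, so that $H(\omega_n)=O(\log n)$. By \eqref{Eq gamma}, for $0\le k\le n$ the pair $(\omega_n,a_1^k)$ determines $x_k^-$ up to $o(1)$. With $n'=n+\lceil\sqrt n\rceil$, the pair $(\omega_n,a_1^{n'})$ determines $x_k$ up to $o(1)$. So by Fano's inequality, uniformly in $0\le k\le n$,
\[
H\big(g(x_k^-)\,|\,\omega_n,a_1^k\big)=o(1),\qquad H\big(g(x_k)\,|\,\omega_n,a_1^{n'}\big)=o(1).
\]
The second estimate gives $H(g(x_1),\dots,g(x_n))\le nh'+o(n)$. Refining the grid, we get $h=h'$. The first estimate and stationarity give
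\[
n\,I\big(a_1;g(x_0^-)\,|\,a_{-\infty}^0\big)\le\sum_{k=0}^{n-1}I\big(a_{k+1};\omega_n\,|\,a_{-\infty}^k\big)+o(n)\le H(\omega_n)+o(n).
\]
So the mutual information on the left is zero. Refining the grid, we get $H(a_1|\F_0)=H(a_1|a_{-\infty}^0)=h$. The chain rule completes the proof.
\end{proof}

Let $W\subseteq E^+$ be the smallest linear subspace that almost surely contains $x_0-\E[x_0|\F_0]$. For a real row vector $u$, let $|u|_W$ be the norm of its restriction to $W$, and put
\[
Q(u)=\Var(ux_0|\F_0),\qquad M(u)=\E[e(ux_0)|\F_0].
\]
Thus $|u|_W=0$ if and only if $ux_0$ is $\F_0$-measurable. The random variables $Q(u)$ and $|M(u)|$ depend only on $u|_W\in W^*$. On bounded subsets of $W^*$ they are Lipschitz in $u$, with deterministic constants.

For $n\ge0$ we have $ux_0=uA^{-n}x_n+uA^{-n}\gamma_n$, and the last term is $\F_n$-measurable. Therefore
\begin{gather}
\Var(ux_0|\F_n)=Q(uA^{-n})\circ\sigma^n,\qquad \big|\E[e(ux_0)|\F_n]\big|=|M(uA^{-n})|\circ\sigma^n, \label{Eq shift}\\
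\big|ux_0-\E[ux_0|\F_n]\big|\le\sqrt d\,|uA^{-n}|_W . \label{Eq osc}
\end{gather}
By \eqref{Eq shift}, if $u$ vanishes on $W$ then so does $uA^{-1}$. Hence $AW=W$. Let $V$ be the smallest rational subspace containing $W$. It is also $A$-invariant.

\begin{Lemma}\label{Lemma zero}
The projection of $\mu$ to $\R^d/(V+\Z^d)$ has zero entropy.
\end{Lemma}

\begin{proof}
The image of $x_0$ in this quotient is $\F_0$-measurable, and hence so is its forward orbit. Let $g$ be a measurable function on the quotient with finitely many values. By Lemma \ref{Lemma entropy},
\[
nh+o(n)\ge H\big(g(x_1),\dots,g(x_n),a_1^n\big)\ge H\big(g(x_1),\dots,g(x_n)\big)+nh. \qedhere
\]
\end{proof}

If $W=\{0\}$ this already proves Theorem \ref{Structure Theorem}, so we assume $W\ne\{0\}$. The next lemma shows that quotients which do not kill $W$ have entropy bounded away from zero.

\begin{Lemma}\label{Lemma gap}
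There is $h_0>0$ such that $H(\gamma_N \bmod V')\ge h_0N$ for all $N\geq 1$ and all $A$-invariant subspaces $V'$ that do not contain $W$.
\end{Lemma}

\begin{proof}
Since $\gamma_{N+n}=A^n\gamma_N+\gamma_n\circ\sigma^N$, the entropy in question is subadditive in $N$. It therefore suffices to prove the bound up to an additive constant depending on $V'$.

As $V'$ splits along $E^+\oplus E^-$, there is a row vector $v$ that vanishes on $V'+E^-$ and has $|v|_W=1$. By compactness, $\E Q(v)\ge s$ for some $s>0$ independent of $V'$. Put $\Xi=\gamma_N\bmod V'$, and for $0\le n\le N$ and $L\geq 1$ let
\[
X=vx_n-\E[vx_n|\F_n],\qquad X_1=\E[X|\F_{n+L}],\qquad X_2=\E[X|\F_n,\Xi].
\]
All three are bounded by $\sqrt d$ and have mean zero given $\F_n$, and $\E X^2\ge s$. By \eqref{Eq osc}, $|X-X_1|=O(\theta^L)$ uniformly in $v$. Also,
\[
vx_n=vA^{n-N}\gamma_N-v\gamma_n+vA^{n-N}x_N .
\]
The first term is a function of $\Xi$ and the second is $\F_n$-measurable, so $|X-X_2|=O_v(\theta^{N-n})$.

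Hence we can fix $L$, independently of $V'$, so that $\E[X_1X_2]\ge s/2$ whenever $N-n$ exceeds a constant depending on $v$. For such $n$, \eqref{Eq Pinsker} gives $I(a_{n+1}^{n+L};\Xi\,|\F_n)\ge s^2/(8d^2)$. By the chain rule, the sum of these mutual informations over $n=0,L,2L,\dots$ is at most $H(\Xi)$. So $h_0=s^2/(8d^2L)$ works.
\end{proof}

\subsection{Perturbing the frequency}

Let $\psi(u)=\E|M(u)|^2$, a continuous function on $W^*$. By \eqref{Eq shift}, $\psi(uA)\le\psi(u)$. So
\[
\Phi(u)=\lim_{n\to\infty}\psi(uA^n)\in[0,1]
\]
exists, is upper semicontinuous on $W^*$, and satisfies $\Phi(uA)=\Phi(u)$. For $\xi\in\Z^d$ and $n\ge0$ we have $\widehat\mu(\xi)=\widehat\mu(\xi A^n)=\E M(\xi A^n)$. Hence
\begin{equation}\label{Eq domination}
|\widehat\mu(\xi)|^2\le\Phi(\xi).
\end{equation}
Since $A$ is expanding on $W$, we can fix a compact set
\[
K\subset\{u\in W^*:\ 0<|u|_W\le 1/(2\sqrt d)\}
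\]
that meets every non-zero orbit $\{uA^m:m\in\Z\}$.

\begin{Lemma}\label{Lemma spread}
For every $\epsilon>0$ there is $\delta\in(0,1)$ with the following property. If $|u|_W\neq0$, then $\PP\big(|M(uA^k)|^2>1-\delta\big)\le\epsilon$ for all large $k$.
\end{Lemma}

\begin{proof}
We first show that $|u|_W\ne0$ implies $Q(u)>0$ almost surely. The zeros of the positive semidefinite form $Q$ make up a random subspace $\mathcal N$. Suppose that the event $\{Q(u)=0\}$ has positive probability. Almost surely on this event, $\Var(ux_0|\F_k)=0$ for all $k\ge0$. By ergodicity of $\sigma^{-1}$ and \eqref{Eq shift}, it follows that almost surely $uA^{-k}\in\mathcal N$ for infinitely many $k$. Apply Theorem \ref{Thm Schmidt} to the sequences $(uA^kw)_k$, for $w$ annihilated by $\mathcal N$. It gives $u\in\mathcal N$ almost surely, that is, $|u|_W=0$.

By compactness there is now $\delta>0$ with $\PP(Q(v)\le2\delta)\le\epsilon/2$ for all $v\in K$. Let $x_0'$ be a conditionally independent copy of $x_0$ given $\F_0$. For $v\in K$ we have $|v(x_0-x_0')|\le1/2$, and so
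\[
1-|M(v)|^2=\E\big[2\sin^2(\pi v(x_0-x_0'))\,\big|\,\F_0\big]\ge Q(v).
\]
For large $k$ there is $n\ge0$ with $v=uA^{k-n}\in K$. By Jensen's inequality and \eqref{Eq shift},
\[
1-|M(uA^k)|^2\ge\E[Q(v)\circ\sigma^n|\F_0]\ge2\delta\,\PP\big(Q(v)\circ\sigma^n>2\delta\,\big|\,\F_0\big).
\]
By Markov's inequality, the right hand side is at least $\delta$ with probability at least $1-\epsilon$.
\end{proof}

\begin{Claim}\label{Claim peel}
For every $\epsilon>0$ there is $\delta>0$ such that, for each non-zero $u\in W^*$ and all $v\in W^*$ that are small enough in terms of $u$ and $\epsilon$,
\[
\Phi(u+v)\ge\epsilon\quad\Longrightarrow\quad\Phi(v)\ge\Phi(u+v)+\delta .
\]
\end{Claim}

\begin{proof}
Represent $u$ and $v$ by row vectors, and let $k\ge R\ge0$. By \eqref{Eq osc}, $e(vA^kx_0)$ is within $O(|vA^R|_W)$ of an $\F_{k-R}$-measurable function of modulus one. By \eqref{Eq shift} and the orthogonality of martingale increments,
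\[
\big\|\E[e(uA^kx_0)|\F_{k-R}]-M(uA^k)\big\|_2^2=\psi(uA^R)-\psi(uA^k)\le\psi(uA^R)-\Phi(u).
\]
Conditioning first on $\F_{k-R}$ and then on $\F_0$, we obtain
\[
\big\|M((u+v)A^k)-M(uA^k)M(vA^k)\big\|_2\le\big(\psi(uA^R)-\Phi(u)\big)^{1/2}+O(|vA^R|_W).
\]
Let $\delta_1$ be the constant that Lemma \ref{Lemma spread} gives for $\epsilon/4$. Choose $R$ large and then $v$ small, so that the right hand side is at most $\delta_1\epsilon/8$. Then for all large $k$,
\[
\psi((u+v)A^k)\le\E\big[|M(uA^k)|^2|M(vA^k)|^2\big]+\frac{\delta_1\epsilon}4\le(1-\delta_1)\psi(vA^k)+\frac{\delta_1\epsilon}2 .
\]
In the limit, $\Phi(u+v)-\epsilon/2\le(1-\delta_1)(\Phi(v)-\epsilon/2)$. The claim follows with $\delta=\delta_1\epsilon/2$.
\end{proof}

\subsection{Persistent frequencies are rational}

\begin{Proposition}\label{Prop rational}
If $\Phi(u)>0$, then $u$ agrees on $W$ with a vector in $\Q^d$.
\end{Proposition}

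Fix such a $u$ for the rest of this section. We may assume that $u$ vanishes on $E^-$. Put $\kappa=\Phi(u)/8$. Our first step is to couple the digits with a stationary sequence of biased phases. On the compact space $(\mathcal D\times\T)^\Z$, with coordinates $(a_t,Y_t)$, consider the continuous $\T$-valued functions
\[
R_t=Y_t-\sum_{k\ge1}uA^{t-k}a_k,\qquad t\in\Z,
\]
and let $\G$ be the $\sigma$-algebra they generate.

\begin{Lemma}\label{Lemma joining}
There is a stationary measure $\PP^*$ on $(\mathcal D\times\T)^\Z$ under which the digits have their original law, $I(a_1^n;\G)=o(n)$, and
\[
\overline e:=\lim_{J\to\infty}\frac1J\sum_{j=1}^Je(Y_j)\quad\text{satisfies}\quad{\rm Re}\,\overline e\ge4\kappa\quad\text{almost surely.}
\]
\end{Lemma}

\begin{proof}
On the original space, choose $\F_0$-measurable $\varphi_t$ with $e(\varphi_t)M(uA^t)=|M(uA^t)|$. Put $Y_t=uA^tx_0+\varphi_t$ modulo $1$. Then $\E e(Y_t)=\E|M(uA^t)|\ge\Phi(u)$. For $i\ge0$, let $\PP_i$ be the law of $(a_{i+t},Y_{i+t})_{t\in\Z}$. By \eqref{Eq gamma}, the value of $R_t$ on this sequence is
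\[
\varphi_{i+t}+\sum_{k=1}^iuA^{i+t-k}a_k,
\]
which is $\F_i$-measurable. So $H_{\PP_i}(a_1^n|\G)\ge nh$ by Lemma \ref{Lemma entropy}.

Let $\PP'$ be a limit point of the Ces\`aro averages of the $\PP_i$. The quantity $H(a_1^n|\G)$ is the infimum of $\E[-\log p(a_1^n|(R_t)_t)]$ over positive continuous probability kernels $p$. It is therefore concave and upper semicontinuous in the measure. Hence $H_{\PP'}(a_1^n|\G)\ge nh$, and so $I_{\PP'}(a_1^n;\G)=o(n)$.

The measure $\PP'$ is stationary and $\int e(Y_0)\,d\PP'\ge8\kappa$. So the invariant event $Z=\{{\rm Re}\,\overline e\ge4\kappa\}$ has positive probability. Let $\PP^*=\PP'(\cdot|Z)$. The law of the digits is ergodic, so conditioning on $Z$ does not change it. Finally,
\[
\PP'(Z)\,I_{\PP^*}(a_1^n;\G)\le I_{\PP'}(a_1^n;\G|1_Z)\le I_{\PP'}(a_1^n;\G)+\log2=o(n). \qedhere
\]
\end{proof}

Given $N$, the contribution of the word $a_1^N$ to the phase at time $t$ is
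\[
z_t=\sum_{k=1}^NuA^{t-k}a_k=uA^{t-N}\gamma_N .
\]
The sequence $(z_t)$ satisfies the linear recurrence given by the characteristic polynomial $P$ of $A$. Let $b$ be twice the sum of the absolute values of the coefficients of $P$, and let $\rho=1/b$. Write $\|\cdot\|$ for the distance to $\Z$.

For $\Lambda\subset\Z$, call a set of words in $\mathcal D^N$ \emph{$(\Lambda,\delta)$-fine} if any two of its words give sequences with $\|z_t-z_t'\|\le\delta$ for all $t\in\Lambda$. Call a partition $(\Lambda,\delta)$-fine if its cells are. There is always a $(\Lambda,\rho)$-fine partition with at most $b^{|\Lambda|}$ cells. The constants in the next lemma do not depend on $N$ or $t$.

\begin{Lemma}\label{Lemma fine}
\begin{enumerate}
\item Let $\Lambda$ be an interval and $0<\delta\le\rho$. Every $(\Lambda,\rho)$-fine set splits into at most $(3/\delta)^d$ sets that are $(\Lambda,\delta)$-fine.
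\item For every $J$ there is $K_J$ such that for every $L$ there is $\tau>0$ with the following property. If $\Lambda\subseteq(t,t+J]$ and $|\Lambda|>D$, then every $(\Lambda,\tau)$-fine set splits into at most $K_J$ sets that are $((t,t+L],\rho)$-fine.
\end{enumerate}
\end{Lemma}

\begin{proof}
In both parts, let $z^0$ be the sequence of one fixed word in the set.

(1) Let $\varepsilon_t$ be the signed distance of $z_t-z_t^0$ from the nearest integer. Substituting $(\varepsilon_t)_{t\in\Lambda}$ into the recurrence gives integers of modulus at most $1/2$. So $(\varepsilon_t)_{t\in\Lambda}$ satisfies the recurrence. These vectors therefore lie in the ball of radius $\rho$, for the supremum norm, in a space of dimension at most $d$. This ball can be covered by $(3/\delta)^d$ balls of radius $\delta/2$.

(2) By Theorem \ref{Thm Schmidt}, the monomials $X^{j-t}$, $j\in\Lambda$, span $\Q[X]/(P)$. So they generate a subgroup of finite index in $\Z[X]/(P)$. There are finitely many choices of $\Lambda-t$, so this index divides some $q=q(J)$. Hence, on a $(\Lambda,\tau)$-fine set, $z_{t+i}-z_{t+i}^0$ is within $O_J(\tau)$ of $q^{-1}\Z$ for $1\le i\le d$. Sort the words into $K_J=q^d$ classes according to the nearest points of $q^{-1}\Z/\Z$. Within a class, $\|z_{t+i}-z'_{t+i}\|=O_J(\tau)$ for $1\le i\le d$. Since $P$ is monic with integer coefficients, this distance is $O_J(b^L\tau)$ for $1\le i\le L$. Now take $\tau$ small.
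\end{proof}

The main step is to show that the $z_t$ carry almost no information.

\begin{Claim}\label{Key claim}
For every $C\in\mathbb N$ there are $((N,N+CN],\rho)$-fine partitions of $\mathcal D^N$ whose entropy, with respect to the law of $a_1^N$, is $o(N)$.
\end{Claim}

\begin{proof}
We work with the measure $\PP^*$. Fix $\eta>0$, and choose parameters in the following order:
\begin{itemize}
\item $J$ such that $\kappa J>D$ and $\E\big|\frac1J\sum_{j=1}^Je(Y_j)-\overline e\big|\le\kappa\eta$;
\item $L\ge J$ such that $\log(2K_J)\le\eta L$, and then $\tau$ as in Lemma \ref{Lemma fine}(2);
\item $\delta\le\rho$, small in terms of the previous parameters;
\item a multiple $m$ of $L$ such that $d\log(3/\delta)\le\eta m$.
\end{itemize}
Then let $N\to\infty$.

\medskip
\noindent\textbf{Two approximate independences.} For $t\in(N,N+CN]$ put
\[
y_t=Y_t-z_t=R_t+\sum_{k>N}uA^{t-k}a_k .
\]
Let $N'=(C+2)N$, and let $\B_1$ be generated by $\G$ and $a_{N+1}^{N'}$. Then $y_t$ is within $O(\theta^N)$ of a $\B_1$-measurable function. Let $[Y_t]$ be a rounding of $Y_t$ to precision $\delta$, and let $\B_2$ be generated by the $[Y_t]$ with $t\in(N,N+CN]$. We claim that
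\begin{equation}\label{Eq indep}
I(a_1^N;\B_1)=o(N)\qquad\text{and}\qquad I(a_1^N;\B_2)=o(N).
\end{equation}
The first quantity equals $H(a_1^N)+H(a_{N+1}^{N'}|\G)-H(a_1^{N'}|\G)$, which is $o(N)$ by Lemmas \ref{Lemma entropy} and \ref{Lemma joining}. The second is at most $H_N+H_{CN}-H_{N+CN}$, where $H_n$ is the $n$-block entropy of the stationary finite-valued process $(a_t,[Y_t])$. This is $o(N)$ because $H_n/n$ converges.

\medskip
\noindent\textbf{Localization.} Divide $(N,N+CN]$ into consecutive intervals $\Lambda_1,\dots,\Lambda_s$ of length $m$ and a remainder of length less than $m$. Define partitions of $\mathcal D^N$ inductively. Let $\ZZ_0$ be trivial, and let $\ZZ_i$ be a $(\Lambda_i,\delta)$-fine refinement of $\ZZ_{i-1}$ of least possible entropy. By \eqref{Eq indep} and the chain rule,
\begin{equation}\label{Eq chain}
\sum_{i=1}^sI(\ZZ_i;\B_l\,|\,\ZZ_{i-1})=o(N),\qquad l=1,2.
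\end{equation}
For $t\in\Lambda_i$, let $\widehat Y_t$, $\widehat y_t$ and $\widehat z_t$ be the conditional expectations of $e(Y_t)$, $e(y_t)$ and $e(z_t)$ given $\ZZ_{i-1}$. The function $e(z_t)$ is within $2\pi\delta$ of a $\ZZ_i$-measurable function. Apply \eqref{Eq Pinsker} to the product $e(Y_t)=e(z_t)e(y_t)$, using $\B_1$, and to the product $e(y_t)=e(-z_t)e(Y_t)$, using $\B_2$. By \eqref{Eq chain} and the Cauchy--Schwarz inequality,
\[
\frac1{sm}\sum_t\Big(\E\big|\widehat Y_t-\widehat z_t\,\widehat y_t\big|+\E\big|\widehat y_t-\overline{\widehat z_t}\,\widehat Y_t\big|\Big)\le O(\delta)+o(1),
\]
where the constant in $O(\delta)$ is absolute. Eliminating $\widehat y_t$ gives
\begin{equation}\label{Eq key}
\frac1{sm}\sum_t\E\Big[|\widehat Y_t|\big(1-|\widehat z_t|^2\big)\Big]\le O(\delta)+o(1).
\end{equation}

\medskip
\noindent\textbf{The entropy bound.} Divide each $\Lambda_i$ into blocks of length $L$. For such a block $(t,t+L]$, consider the $\ZZ_{i-1}$-measurable set
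\[
\Lambda=\{j\in(t,t+J]:\ |\widehat Y_j|\ge\kappa\}.
\]
By the choice of $J$, stationarity and Markov's inequality, with probability at least $1-\eta$ we have $\frac1J\sum_{j=t+1}^{t+J}|\widehat Y_j|\ge3\kappa$. In that case $|\Lambda|\ge2\kappa J>D$.

Call a word \emph{regular} for this block if $|\Lambda|>D$ and $|e(z_j)-\widehat z_j|\le\tau$ for all $j\in\Lambda$. By Chebyshev's inequality, the probability $p_t$ of an irregular word satisfies
\[
p_t\le\eta+\frac1{\kappa\tau^2}\sum_{j=t+1}^{t+J}\E\Big[|\widehat Y_j|\big(1-|\widehat z_j|^2\big)\Big].
\]
By \eqref{Eq key}, if $\delta$ is small enough and $N$ is large, then the average of $p_t$ over all blocks is at most $2\eta$.

The regular words in a cell of $\ZZ_{i-1}$ form a $(\Lambda,\tau)$-fine set. Split this set as in Lemma \ref{Lemma fine}(2), and split the irregular words of the cell into at most $b^L$ sets that are $((t,t+L],\rho)$-fine. We obtain a $((t,t+L],\rho)$-fine partition whose entropy given $\ZZ_{i-1}$ is at most $\log(2K_J)+p_tL\log b$.

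Join these partitions over the blocks in $\Lambda_i$ and apply Lemma \ref{Lemma fine}(1). The result is a $(\Lambda_i,\delta)$-fine refinement of $\ZZ_{i-1}$. By the minimality of $\ZZ_i$,
\[
H(\ZZ_i|\ZZ_{i-1})\le2\eta m+L\log b\sum_{(t,t+L]\subseteq\Lambda_i}p_t ,
\]
where the sum is over the blocks. Summing over $i$ gives $H(\ZZ_s)\le2\eta(1+\log b)CN$. Making $\ZZ_s$ fine on the remainder interval costs at most $m\log b$. Since $\eta$ was arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop rational}]
Let $\RR$ be the space of real sequences $(\ell_j)_{j\in\Z}$ satisfying the recurrence $P$. Identify it with $\R^d$ through $(\ell_1,\dots,\ell_d)$. The shift on $\RR$ is then an integer matrix $\widetilde A$ with characteristic polynomial $P$. Write $\RR=\RR^+\oplus\RR^-$ as in Section \ref{Section digits}.

A non-zero $\ell\in\Z^d$ has $\ell^+\ne0$. Otherwise it would generate a rational invariant subspace with all eigenvalues in the closed unit disc, and these would be roots of unity by Kronecker's theorem. The projection $\ell\mapsto\ell^+$ has algebraic entries, so Liouville's inequality gives constants $c_0,k_0>0$ such that (compare \cite{Katznelson})
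\begin{equation}\label{Eq Liouville}
|\ell^+|\ge c_0|\ell|^{-k_0}\qquad\text{for all }\ell\in\Z^d\setminus\{0\}.
\end{equation}
Define $U:\R^d\to\RR^+$ by $Uw=(uA^jw)_{j}$, so that $UA=\widetilde AU$.

Let $C$ be large. In what follows, the constants in the exponents $O(N)$ do not depend on $C$. Take the partitions from Claim \ref{Key claim}, and let $\Gamma_N\subset\Z^d$ consist of the differences $\gamma_N-\gamma_N'$ coming from two words in a common cell. Let $V_N$ be the span of the vectors $A^j\gamma$ with $0\le j<d$ and $\gamma\in\Gamma_N$. This subspace is rational and invariant. Since $\gamma_N\bmod V_N$ is constant on cells, its entropy is $o(N)$. So by Lemma \ref{Lemma gap}, $V\subseteq V_N$ for all large $N$.

Each $\gamma\in\Gamma_N$ satisfies $|\gamma|\le e^{O(N)}$ and $\|uA^j\gamma\|\le\rho$ for $1\le j\le CN$. As in Lemma \ref{Lemma fine}(1), the signed distances of these numbers from $\Z$ agree with some $\varepsilon\in\RR$, and $\ell=U\gamma-\varepsilon$ lies in $\Z^d$. The vector $\widetilde A^{CN-d}\varepsilon$ is bounded. Therefore
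\[
|U\gamma-\ell^+|=|\varepsilon^+|=O(\theta^{CN}),\qquad|\ell|\le e^{O(N)} .
\]
The same bounds hold for the pairs $(A^j\gamma,\widetilde A^j\ell)$ with $0\le j<d$.

Fix $w\in V\cap\Z^d$. By Cramer's rule there is a positive integer $q_N\le e^{O(N)}$ such that $q_Nw$ is a combination of at most $d$ of the vectors $A^j\gamma$, with integer coefficients of size $e^{O(N)}$. So for all large $N$ there is $\ell^{(N)}\in\Z^d$ with
\[
\big|q_NUw-(\ell^{(N)})^+\big|\le e^{O(N)}\theta^{CN},\qquad|\ell^{(N)}|\le e^{O(N)} .
\]
The integer vector $q_{N+1}\ell^{(N)}-q_N\ell^{(N+1)}$ has norm at most $e^{O(N)}$, and its component in $\RR^+$ has norm at most $e^{O(N)}\theta^{CN}$. If $C$ is large enough, \eqref{Eq Liouville} forces it to vanish for all large $N$. So $\ell^{(N)}/q_N$ is eventually equal to some $\widetilde Uw\in\Q^d$, and $Uw=(\widetilde Uw)^+$.

By \eqref{Eq Liouville}, the last equation determines $\widetilde Uw$ uniquely. Hence $\widetilde U$ extends to a linear map $V\to\RR$, defined over $\Q$, with $\widetilde UA=\widetilde A\widetilde U$. This map sends $W\subseteq E^+$ into $\RR^+$, so $\widetilde U=U$ on $W$. The $0$-th term of the sequence $\widetilde Uw$ is thus a rational linear form on $V$ that agrees with $u$ on $W$. Any rational extension of it to $\R^d$ is as required.
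\end{proof}

\subsection{Proofs of Theorems \ref{Structure Theorem} and \ref{Main Theorem}}\label{Section final}

\begin{proof}[Proof of Theorem \ref{Structure Theorem}]
The entropy assertion is Lemma \ref{Lemma zero}. Let $\delta$ be the constant that Claim \ref{Claim peel} gives for $\epsilon^2$, and put
\[
S_j=\{u\in W^*:\ \Phi(u)\ge\epsilon^2+j\delta\},\qquad j\ge0 .
\]
These sets are closed and invariant under $A^{\pm1}$, and $S_r=\emptyset$ for $r=\lceil1/\delta\rceil$.

By Claim \ref{Claim peel}, every $c\in S_j\cap K$ has a neighbourhood whose intersection with $S_j$ lies in $c+S_{j+1}$. By compactness, $S_j\cap K\subseteq F_j+S_{j+1}$ for a finite set $F_j\subseteq S_j$. Since $K$ meets every non-zero orbit, each non-zero element of $S_j$ has the form
\[
cA^m+v,\qquad c\in F_j,\quad m\in\Z,\quad v\in S_{j+1}.
\]
By Proposition \ref{Prop rational}, the elements of $F_0\cup\dots\cup F_{r-1}$ are the restrictions to $W$ of the vectors in some finite set $F\subset\Q^d$.

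Now let $|\widehat\mu(\xi)|\ge\epsilon$. Then $\xi|_W\in S_0$ by \eqref{Eq domination}. Apply the decomposition above repeatedly. The remainder becomes zero after some $s\le r$ steps, so that $\xi-\sum_{i\le s}c_iA^{m_i}$ vanishes on $W$. This vector is rational, so it also vanishes on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main Theorem}]
No eigenvalue of $A$ is a root of unity, since otherwise a power of $T_A$ would act trivially on an algebraic factor. So some power of $A$ is non-degenerate. Replace $A$ by this power, and $\mu$ by one of its finitely many ergodic components. The hypotheses are preserved, and Theorem \ref{Structure Theorem} now holds with $V=\R^d$.

It suffices to prove \eqref{Eq multiple} for characters $f_l(x)=e(\xi_lx)$. The two integrals are equal when $\sum_l\xi_lB^{n_l}=0$, and otherwise the second one vanishes. So if \eqref{Eq multiple} fails, Theorem \ref{Structure Theorem} gives fixed $c_1,\dots,c_s\in\Q^d$ and a sequence of solutions of
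\begin{equation}\label{Eq vector}
\sum_{l=1}^k\xi_lB^{n_l}=\sum_{i=1}^sc_iA^{m_i}\ne0,\qquad\min_ln_l\to\infty .
\end{equation}
In case (1), choose a basis of $\overline{\Q}^d$ adapted to the joint generalized eigenspaces of $A$ and $B$. In case (2), use the standard basis. Along a subsequence, one fixed coordinate of \eqref{Eq vector} is non-zero. In this coordinate, the left hand side is a sum of terms $p(n_l)\beta^{n_l}$, and the right hand side is a sum of terms $p(m_i)\alpha^{m_i}$. Here $\alpha$ and $\beta$ are eigenvalues of $A$ and $B$, and the $p$ are fixed polynomials with algebraic coefficients.

Every pair $(\alpha,\beta)$ that occurs is multiplicatively independent. In case (2) this follows from the hypothesis, since $\alpha$ is not a root of unity. In case (1) only one pair occurs, and $\beta^p-\alpha^q$ is an eigenvalue of $B^p-A^q$, so the same reasoning applies. Choose a number field and a set of places $S$ for which all the $\alpha,\beta$ are $S$-units and all the coefficients are $S$-integers. The logarithmic embedding of the $S$-units is discrete with finite kernel, so there is $c>0$ such that for these pairs
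\begin{equation}\label{Eq height}
{\rm Ht}(\beta^n:\alpha^m)\ge e^{c\max(|n|,|m|)}\qquad\text{for all } n,m\in\Z.
\end{equation}

Move all terms to one side, discard those that are zero, and partition the rest into minimal vanishing subsums. The two sides were non-zero, so one of these subsums contains terms from both sides. Let $X$ be the projective point whose coordinates are its terms. Let $R$ be the largest modulus of an exponent $n_l$ or $m_i$ that occurs in it, so that $R\to\infty$. Then
\[
\prod_i\prod_{v\in S}|X_i|_v\le R^{O(1)}.
\]
On the other hand, apply \eqref{Eq height} to a term whose exponent has modulus $R$ and a term from the opposite side. This gives ${\rm Ht}(X)\ge e^{cR}R^{-O(1)}$. We thus obtain infinitely many points satisfying the conditions of Theorem \ref{Thm Evertse}, with boundedly many coordinates. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
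We check that $\mu$ has positive entropy on all algebraic factors. Each $T_A^k$-ergodic component of $\mu$ has entropy $kh_\mu(T_A)$. In case (a) the only algebraic factor of $T_A^k$ is $\T^d$ itself, so there is nothing more to prove.

In case (b), suppose that a component has zero entropy on $\T^d/G$. Relative entropy is at most the topological entropy of the fibres \cite{LW}, so $kh_\mu(T_A)\le h_{\rm top}(T_A^k|_G)$. By Kronecker's theorem, the action on $\T^d/G$ has an eigenvalue $\alpha^k$ with $|\alpha|>1$. Hence
\[
h_{\rm top}(T_A^k|_G)\le k\big(h_{\rm top}(T_A)-\log|\alpha|\big),
\]
contrary to the assumption. So Theorem \ref{Main Theorem} applies in both cases.
\end{proof}

\end{document}
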